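\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\llb}{\llbracket}
\newcommand{\rrb}{\rrbracket}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}_p}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}

\begin{document}

\title{The surface group conjecture for pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the pro-$p$ analog of the surface group conjecture for every odd prime $p$. More precisely, we show that if
\begin{equation*}
m < \frac{p-2}{p-1}\,(d-1),
\end{equation*}
then in almost every pro-$p$ group with $d$ generators and $m$ relators, all closed subgroups of infinite index are free. Thus this property does not single out the Demushkin groups among the non-free one-relator pro-$p$ groups.
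\end{abstract}

\maketitle

\section{Introduction}

Strebel proved in \cite{Str} that the cohomological dimension of a Poincar\'e duality group drops upon passing to any subgroup of infinite index. In dimension two, this recovers the classical fact that such subgroups of a surface group are free. The surface group conjecture, in one of its standard forms (see \cite{CFR, GKL}), is the converse: an infinite one-relator group whose subgroups of infinite index are all free should be a free group or a surface group. After partial results in \cite{W1, GKL}, the conjecture was proved by Wilton in \cite{W2}, where the same conclusion is reached for cubulated hyperbolic groups.

Among pro-$p$ groups, the role of surface groups is played by the Demushkin groups. These are the finitely generated pro-$p$ groups $G$ for which $H^2(G,\F)$ is one-dimensional and the cup product on $H^1(G,\F)$ is non-degenerate. By \cite[I.4.5, Exercise 5]{Ser} or \cite[Theorem 2]{Lab}, every closed subgroup of infinite index in a Demushkin group is free pro-$p$. This fact underlies the proof of Howson's theorem for these groups by Shusterman and Zalesskii in \cite{ShZ}, and the proof of the Hanna Neumann conjecture for them by Jaikin-Zapirain and Shusterman in \cite{JS}.

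One is thus led to ask whether free groups and Demushkin groups are the only infinite one-relator pro-$p$ groups with this property. Besides Wilton's theorem, there is evidence from the open subgroups: Dummit and Labute showed in \cite{DL} that a finitely generated noncyclic pro-$p$ group is Demushkin if all of its open subgroups are one-relator groups. We show that the answer is nevertheless negative. For odd $p$, the property is shared by almost all pro-$p$ groups with few relators.

\begin{theorem} \label{Main}
Let $p$ be an odd prime, let $F$ be a free pro-$p$ group of finite rank $d$, and let $m$ be a positive integer with
\begin{equation} \label{RangeEq}
m < \frac{p-2}{p-1}\,(d-1).
\end{equation}
For almost every $(r_1, \dots, r_m) \in F^m$ with respect to the Haar measure, the pro-$p$ group
\begin{equation}
G = F / \langle\langle r_1, \dots, r_m \rangle\rangle
\end{equation}
has cohomological dimension at most $2$, and every closed subgroup of infinite index in $G$ is free pro-$p$.
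\end{theorem}

Since nonempty open sets have positive measure, the relators may be prescribed modulo any open normal subgroup of $F$. This gives the following.

\begin{cor} \label{MainCor}
Let $p$ be an odd prime.
\begin{enumerate}
\item For every $d \geq 4$ (and for $d = 3$ if $p \geq 5$) there is a $d$-generated one-relator pro-$p$ group that is neither free nor Demushkin, and whose closed subgroups of infinite index are all free. This group contains no Demushkin subgroup, of finite or infinite rank.
\item For every $n \geq 2$ there is a finitely presented pro-$p$ group of cohomological dimension $n$ that is not a Poincar\'e duality group, and whose closed subgroups of infinite index all have cohomological dimension less than $n$.
\end{enumerate}
\end{cor}

The word `almost' cannot be removed from Theorem \ref{Main}, as the relator $[x_1,x_2]$ shows. We do not claim that the range \eqref{RangeEq} is optimal, and our examples are not explicit. For $p=2$ the argument gives nothing, and the conjecture remains open.

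The proof is a first moment computation of the kind used for random pro-$p$ groups by Boston and Ellenberg in \cite{BE}. A non-free subgroup $H$ carries a nonzero $2$-cycle $\lambda$, and $\lambda$ has an image in each open subgroup containing $H$. There are about $p^{(d-1)n/(p-1)}$ subgroups of index $n$ in $F$, and each of them has $p^{mn}$ chains that might be this image. To be a cycle, a chain has to satisfy about $(d-1)n$ equations. If these equations were independent, inequality \eqref{RangeEq} would make the existence of $\lambda$ an event of probability zero.

The difficulty is that the equations need not be independent. The number of independent ones is governed by the submodule of $\F\llb H \backslash G \rrb$ generated by $\lambda$, and this may fill an arbitrarily small proportion of the whole module. We call that proportion the \emph{density} of the submodule (see Definition \ref{DensDef}). For $H = 1$, the integrality of the density is a case of the pro-$p$ Atiyah conjecture, which is proved in \cite{JS} for groups with enough torsion-free $p$-adic analytic quotients. We have no control over the quotient through which $G$ acts on $H \backslash G$, so we use a different source of integrality: we make $H$ as large as possible. Call a closed subgroup \emph{weakly maximal} if it is maximal among the closed subgroups of infinite index. Our second result holds for every prime.

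\begin{theorem} \label{Second}
Let $H$ be a weakly maximal subgroup of a finitely generated pro-$p$ group $G$, and suppose that no open subgroup of $H$ has an open normalizer in $G$. Then every nonzero closed submodule of $\F\llb H \backslash G\rrb$ has density $1$.
\end{theorem}

To prove this, we attach to a submodule the algebra of functions that multiply it into itself. This device is borrowed from the control theory of ideals in completed group algebras, as developed by Ardakov in \cite{A}. The weakly maximal subgroups left out by Theorem \ref{Second} are dealt with using Zelmanov's theorem on torsion pro-$p$ groups.

\section{Preliminaries}

\subsection{Permutation modules}

Throughout, subgroups and submodules are closed, homomorphisms are continuous, and $\dim$ is the dimension over $\F$. The prime $p$ is arbitrary unless stated otherwise. We refer to \cite{NSW, RZ} for standard facts on pro-$p$ groups.

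Let $G$ be a finitely generated pro-$p$ group, put $\Lambda = \F\llb G \rrb$, let $H$ be a subgroup of $G$, and put $X = H \backslash G$. We view the right $\Lambda$-module $\F\llb X \rrb$ as the module of $\F$-valued measures on $X$. It is dual to the algebra $C(X)$ of locally constant functions $X \to \F$, on which $G$ acts from the left. We write $\langle \mu, f\rangle$ for the pairing, and $M^\perp$ for the annihilator of a subspace $M$. A measure can be multiplied by a function, according to the rule
\begin{equation}
\langle f \mu, f' \rangle = \langle \mu, f f' \rangle .
\end{equation}

Since $\Lambda$ is local, the measures of total mass zero form the unique maximal submodule $I_X$ of $\F\llb X \rrb$. It is a quotient of the augmentation ideal of $\Lambda$, so it is finitely generated.

\subsection{Homology}

Let $F$ be the free pro-$p$ group on $x_1, \dots, x_d$. The Fox derivatives of $a \in F$ are defined by the equality
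\begin{equation}
a - 1 = \sum_{l=1}^d \partial_l a \cdot (x_l - 1)
\end{equation}
in $\F\llb F \rrb$, and we write $\partial a = (\partial_1 a, \dots, \partial_d a)$. We have $\partial (ab) = \partial a + a\, \partial b$. For a finite left $F$-module $W$, the cocycles $\xi \colon F \to W$ correspond bijectively to the tuples $(\xi(x_1), \dots, \xi(x_d)) \in W^d$, and
\begin{equation} \label{FoxEq}
\xi(a) = \sum_{l=1}^d \partial_l a \cdot \xi(x_l).
\end{equation}

Suppose now that $G = F/\langle\langle r_1, \dots, r_m\rangle\rangle$, and let $J$ be the $m \times d$ matrix over $\Lambda$ with rows $\partial r_1, \dots, \partial r_m$. Multiplication by $J$ fits into an exact sequence of left $\Lambda$-modules
\begin{equation} \label{ResEq}
\Lambda^m \xrightarrow{\ J\ } \Lambda^d \to \Lambda \to \F \to 0 .
\end{equation}

\begin{defi}
A subgroup $H$ of $G$ is \emph{singular} (for the given presentation) if there is a nonzero $\lambda \in \F\llb H\backslash G\rrb^m$ with $\lambda J = 0$.
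\end{defi}

\begin{lem} \label{SingLem}
Let $H$ be a subgroup of $G$.
\begin{enumerate}
\item If $H$ is not singular, then $H$ is free pro-$p$. If the trivial subgroup is not singular, then $G$ has cohomological dimension at most $2$.
\item If $H$ is singular, then so is every open subgroup of $H$, and so is every subgroup of $G$ that contains $H$.
\end{enumerate}
\end{lem}

\begin{proof}
The sequence \eqref{ResEq} is the beginning of a free resolution. By Shapiro's lemma, $H_2(H,\F)$ is therefore a quotient of the kernel of $J$ on $\F\llb H \backslash G\rrb^m$. A pro-$p$ group with vanishing second homology is free, and if $J$ is injective on $\Lambda^m$ then the resolution has length $2$. This proves (1).

If $H_0$ is open in $H$, summation over the fibers embeds $\F\llb H \backslash G\rrb$ in $\F\llb H_0 \backslash G\rrb$, so $H_0$ is singular whenever $H$ is.

Next, let $H \leq H'$ with $H'$ not singular. If $H_1$ is an open subgroup of $H'$, then $\F[H_1 \backslash H']$ has a finite filtration with trivial one-dimensional factors. Inducing to $G$, we get a finite filtration of $\F\llb H_1 \backslash G\rrb$ with factors $\F\llb H' \backslash G\rrb$, so $H_1$ is not singular. As $\F\llb H \backslash G\rrb$ is the inverse limit of these modules over the $H_1$ containing $H$, the subgroup $H$ is not singular either.
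\end{proof}

\subsection{Weakly maximal subgroups}

In a finitely generated pro-$p$ group, every subgroup of infinite index lies in a weakly maximal one. Indeed, if the union of a chain of subgroups is dense in an open subgroup $V$, then some member of the chain maps onto the finite group $V/\Phi(V)$ and hence equals $V$. So Zorn's lemma applies.

The next lemma adapts an argument from Wilson's structure theory of just infinite groups (see \cite{Wils}).

\begin{lem} \label{FiniteWMLem}
Let $\Gamma$ be a finitely generated pro-$p$ group with a finite weakly maximal subgroup $E$. Then some open subgroup of $\Gamma$ has an infinite quotient $\Delta$ in which every subgroup with an open normalizer is finite or open.
\end{lem}

\begin{proof}
We induct on $|E|$. The group $\Gamma$ is infinite, and we may assume that it has an infinite subgroup $L$ of infinite index with an open normalizer, since otherwise we can take $\Delta = \Gamma$. Choose an open normal subgroup $P$ of $\Gamma$ that normalizes $L$ and meets $E$ trivially, and replace $L$ by $L \cap P$. By weak maximality, every nontrivial $E$-invariant subgroup of $P$ is open.

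Let $L_0$ be minimal among the nontrivial intersections of $E$-conjugates of $L$. It is normal in $P$ and has infinite index, so its stabilizer $E_0$ in $E$ is a proper subgroup. Distinct $E$-conjugates of $L_0$ intersect trivially, hence they commute. Their product $P_0$ is $E$-invariant and therefore open. In particular, $L_0$ is infinite.

The center of $P_0$ is $E$-invariant too. If it is nontrivial then it is open and abelian, and we can take $\Delta = \Z$. Otherwise $P_0$ is the direct product of the conjugates of $L_0$. Factoring out all of them but $L_0$, we exhibit $L_0 \rtimes E_0$ as a quotient of the open subgroup $P_0E_0$.

If $L'$ is a nontrivial $E_0$-invariant subgroup of $L_0$, then the product of the $E$-conjugates of $L'$ is open in $P_0$, so $L'$ is open in $L_0$. Hence $E_0$ is weakly maximal in $L_0 \rtimes E_0$, and the inductive hypothesis applies to this group.
\end{proof}

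\section{The density}

In this section $G$ is a finitely generated pro-$p$ group, $H$ is a subgroup of infinite index, and $X = H \backslash G$. For an open normal subgroup $N$ of $G$ we put $X_N = HN \backslash G$. Given a submodule $M$ of $\F\llb X \rrb$, we denote its image in $\F[X_N]$ by $M_N$.

\begin{defi} \label{DensDef}
The \emph{density} of $M$ is
\begin{equation}
\delta(M) = \sup_{N \lhd_o G} \delta_N(M), \qquad \text{where} \quad \delta_N(M) = \frac{\dim M_N}{|X_N|}.
\end{equation}
\end{defi}

A nonzero submodule has positive density. To compare the numbers $\delta_N(M)$, consider open normal subgroups $N' \leq N$ of $G$ with
\begin{equation} \label{StepEq}
[N : N'] = p, \qquad HN' \neq HN,
\end{equation}
and pick $z \in N \setminus N'$. As $z$ is central modulo $N'$, it commutes with the action of $G$ on $X_{N'}$. Its orbits are the fibers of the map $x \mapsto \bar x$ from $X_{N'}$ to $X_N$, and they have size $p$. Consequently, for every $a \in G$ that acts trivially on $X_N$, there is a unique function $\chi_a \in C(X_N)$ such that
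\begin{equation} \label{ChiEq}
x a = x z^{\chi_a(\bar x)}, \qquad x \in X_{N'}.
\end{equation}

\begin{lem} \label{LayerLem}
In this situation, for every submodule $M$ of $\F\llb X\rrb$ there is a submodule $A$ of $\F[X_N]$ such that
\begin{equation} \label{LayerEq}
\dim M_{N'} \geq \dim M_N + (p-1) \dim A,
\end{equation}
and such that $A$ contains $M_N$ as well as $\chi_a M_N$, for every $a \in G$ that acts trivially on $X_N$.
\end{lem}

\begin{proof}
Put $Y = \F[X_{N'}]$ and $t = z-1$. Then $Y$ is free over $\F[t]/(t^p)$, and for $0 \leq i < p$, multiplication by $t^i$ identifies the $G$-module $Y/Yt = \F[X_N]$ with $Yt^i/Yt^{i+1}$. Let $A_i$ be the submodule of $\F[X_N]$ that corresponds to the image of $M_{N'} \cap Yt^i$. We have
\begin{equation}
\dim M_{N'} = \sum_{i=0}^{p-1} \dim A_i, \qquad M_N = A_0 \subseteq A_1 \subseteq \dots \subseteq A_{p-1},
\end{equation}
where the inclusions hold because $M_{N'}t \subseteq M_{N'}$. So \eqref{LayerEq} holds for $A = A_1$.

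Since $z^s - 1 \equiv st$ modulo $t^2$, equation \eqref{ChiEq} gives
\begin{equation}
\mu (a-1) \equiv (\chi_a \mu)\, t \pmod{Yt^2}
\end{equation}
for every $\mu \in M_{N'}$. The left hand side lies in $M_{N'}$, so $\chi_a M_N \subseteq A_1$.
\end{proof}

Any inclusion between open normal subgroups of $G$ can be refined into steps of index $p$ through normal subgroups of $G$. Lemma \ref{LayerLem} thus yields the following, which is a counterpart of \cite[Lemma 4.2]{JS}.

\begin{cor} \label{MonCor}
If $N' \leq N$ are open normal subgroups of $G$, then $\delta_{N'}(M) \geq \delta_N(M)$. In particular, $\delta(M)$ is the limit of $\delta_N(M)$ along any descending chain of open normal subgroups with trivial intersection.
\end{cor}

We fix such a chain, starting at $G$, in which all steps have index $p$. After discarding repetitions among the sets $X_N$, we obtain a tower
\begin{equation} \label{TowerEq}
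X_0 \leftarrow X_1 \leftarrow X_2 \leftarrow \cdots, \qquad |X_j| = p^j,
\end{equation}
with inverse limit $X$, each step of which comes from a pair as in \eqref{StepEq}. We write $M_j$ and $\delta_j(M)$ for the image and the proportion at the level $X_j$.

Let us call a submodule of $\F\llb X \rrb$ \emph{saturated} if every strictly larger submodule has strictly larger density.

\begin{lem} \label{SatLem}
Every submodule $M$ of $\F\llb X \rrb$ lies in a saturated submodule of the same density.
\end{lem}

\begin{proof}
The density of the closure of a directed union of submodules is the supremum of their densities, because each $\F[X_N]$ is finite. By Zorn's lemma, there is a maximal element among the submodules of density $\delta(M)$ that contain $M$.
\end{proof}

\section{Integrality}

We keep the notation of the previous section. Our aim is to prove Theorem \ref{Second}, and to deduce that in the search for a singular subgroup we may restrict ourselves to subgroups for which the density takes only the values $0$ and $1$.

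A \emph{multiplier} of a submodule $M$ of $\F\llb X \rrb$ is a function $f \in C(X)$ with $fM \subseteq M$. The main step is the following proposition.

\begin{prop} \label{ControlProp}
Suppose that $\F\llb X \rrb$ has a saturated submodule $M$ whose only multipliers are the constant functions. Then $H$ acts on $X$ through a finite quotient.
\end{prop}

\begin{proof}
Put $\theta = \delta(M)$. For a $G$-invariant subspace $\mathcal F$ of $M^\perp$, let $\mathcal F M$ be the submodule spanned by the measures $f\mu$ with $f \in \mathcal F$ and $\mu \in M$. A function $g \in C(X)$ annihilates $M^\perp M$ if and only if
\begin{equation}
\langle g\mu, f\rangle = 0 \qquad \text{for all } \mu \in M,\ f \in M^\perp,
\end{equation}
that is, if and only if $g$ is a multiplier of $M$. Our assumption therefore says that $M^\perp M = I_X$. Now $M^\perp$ is the union of its finite-dimensional invariant subspaces, and $I_X$ is finitely generated. By Nakayama's lemma, $\mathcal F M = I_X$ for some finite-dimensional $\mathcal F$. Set
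\begin{equation}
\Omega = \big\{ \nu \in \F\llb X \rrb \ \big| \ \langle \nu, f \rangle \neq 0 \text{ for some } f \in \mathcal F \big\}.
\end{equation}
This set is compact and disjoint from $M$. The equality $\mathcal F M = I_X$ means that
\begin{equation} \label{EscapeEq}
gM \cap \Omega \neq \emptyset \qquad \text{for every nonconstant } g \in C(X).
\end{equation}

Let $\nu \in \Omega$. Since $M$ is saturated, we have $\delta_j(M + \nu\Lambda) > \theta$ for some $j$. This inequality depends only on the image of $\nu$ in $\F[X_j]$, and by Corollary \ref{MonCor} it persists as $j$ grows. By compactness, a single $j_0$ serves all $\nu \in \Omega$. As $\delta_{j_0}$ takes finitely many values, there is a $c > 0$ such that
\begin{equation} \label{GapEq}
\delta_j(M + \nu \Lambda) \geq \theta + c \qquad \text{for all } \nu \in \Omega, \ j \geq j_0.
\end{equation}
Choose $j_1 \geq j_0$ with $\delta_{j_1}(M) > \theta - c$.

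Let $j \geq j_1$, and let $a \in G$ act trivially on $X_j$. We claim that the function $\chi_a \in C(X_j)$, which describes the action of $a$ on $X_{j+1}$, is constant. If not, then by \eqref{EscapeEq} there is a $\mu \in M$ such that $\nu = \chi_a \mu$ lies in $\Omega$. The image of $\nu$ in $\F[X_j]$ belongs to $\chi_a M_j$, so the module $A$ of Lemma \ref{LayerLem} contains $(M + \nu\Lambda)_j$. From \eqref{LayerEq} and \eqref{GapEq} we get
\begin{equation}
\delta_{j+1}(M) > \frac{(\theta - c) + (p-1)(\theta + c)}{p} \geq \theta,
\end{equation}
which is absurd. This proves the claim.

If moreover $a \in H$, then $a$ fixes a point of $X_{j+1}$, so the constant $\chi_a$ is zero, and $a$ acts trivially on $X_{j+1}$. By induction, every element of $H$ that acts trivially on the finite set $X_{j_1}$ acts trivially on $X$.
\end{proof}

We say that a subgroup $H$ of infinite index is \emph{critical} in $G$ if every nonzero submodule of $\F\llb H \backslash G\rrb$ has density $1$. The next statement contains Theorem \ref{Second}.

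\begin{prop} \label{DichProp}
Let $H$ be a weakly maximal subgroup of $G$ that is not critical. Then there is an open subgroup $V$ of $G$ containing $H$, such that the normal core of $H$ in $V$ is open in $H$, and $H$ is not critical in $V$.
\end{prop}

\begin{proof}
By Lemma \ref{SatLem}, there is a saturated submodule $M$ of $\F\llb X \rrb$ with $0 < \delta(M) < 1$. Its multipliers form a $G$-invariant unital subalgebra $\mathcal A$ of $C(X)$. The partition of $X$ into the sets on which all of $\mathcal A$ is constant is $G$-invariant, so it is the partition into the fibers of $X \to V \backslash G$ for some subgroup $V$ containing $H$. A unital algebra of locally constant $\F$-valued functions that separates the points of a profinite space contains all such functions. Hence
\begin{equation}
\mathcal A = C(V \backslash G).
\end{equation}

Suppose that $V = H$. Multiplying a nonzero measure in $M$ by the indicator function of a suitable open and closed set, we find a measure of nonzero total mass in $M$. It generates $\F\llb X\rrb$, contrary to $\delta(M) < 1$. So $V \neq H$, and $V$ is open by weak maximality.

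The indicator functions of the fibers of $X \to V \backslash G$ are multipliers. Therefore $M$ is the direct sum of the $[G:V]$ translates of the $V$-module
\begin{equation}
M' = M \cap \F\llb H \backslash V\rrb .
\end{equation}
Computing with the open normal subgroups of $G$ that lie in $V$, we see that induction from $V$ to $G$ preserves densities. It follows that $\delta(M') = \delta(M)$, so $H$ is not critical in $V$. It also follows that $M'$ is saturated.

A multiplier of $M'$, extended by zero, is a multiplier of $M$, so it is constant on $H \backslash V$. Proposition \ref{ControlProp}, applied to the group $V$, now shows that the core of $H$ in $V$ has finite index in $H$.
\end{proof}

\begin{cor} \label{CritCor}
Suppose that $p$ is odd, and let $\mathcal S$ be a nonempty family of subgroups of infinite index in $G$. Assume that with each of its members $H$, the family $\mathcal S$ contains all open subgroups of $H$, and all subgroups of infinite index in $G$ that contain $H$. Then some member of $\mathcal S$ is critical in $G$.
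\end{cor}

\begin{proof}
Suppose not. Then Proposition \ref{DichProp} applies to every weakly maximal member of $\mathcal S$.

We first show that no $K \in \mathcal S$ is normal in an open subgroup $U$ with $U/K \cong \Z$. Given such a $K$, let $H$ be a weakly maximal subgroup containing it. Then $H \cap U = K$, so $K$ is open in $H$. Take $V$ as in Proposition \ref{DichProp}, and let $K'$ be the core of $H$ in $V$. The group $(U \cap V)/(K \cap K')$ is an extension of $\Z$ by a finite normal subgroup, so $V/K'$ is virtually $\Z$.

As $p$ is odd, $\Z$ has no automorphism of order $p$, so the center of $V/K'$ is open. By Schur's theorem, the commutator subgroup of $V/K'$ is finite. Hence the torsion elements of $V/K'$ form a finite normal subgroup with quotient $\Z$. By weak maximality, this subgroup is $H/K'$. Thus $\F\llb H \backslash V\rrb$ is the power series ring $\F\llb \Z \rrb$, whose nonzero ideals have finite codimension. So $H$ is critical in $V$, a contradiction.

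Now let $H$ be any weakly maximal member of $\mathcal S$, and take $V$ and $K'$ as before. Then $K' \in \mathcal S$, and $H/K'$ is a finite weakly maximal subgroup of $V/K'$. Lemma \ref{FiniteWMLem} provides an open subgroup $U$ of $G$ and a normal subgroup $K \in \mathcal S$ of $U$, such that in the infinite group $\Delta = U/K$, every subgroup with an open normalizer is finite or open.

By Zelmanov's theorem \cite{Z}, a finitely generated torsion pro-$p$ group is finite. So $\Delta$ has an element $g$ of infinite order, and by the first part of the proof, $\langle g \rangle$ is not open in $\Delta$. The preimage of $\langle g\rangle$ in $U$ therefore lies in a weakly maximal subgroup $H_1 \in \mathcal S$. By Proposition \ref{DichProp}, $H_1$ has an open subgroup $K_1$ with an open normalizer in $G$.

Consider the image $L$ of $K_1 \cap U$ in $\Delta$. It has an open normalizer. It is infinite, as it contains a nontrivial power of $g$. It has infinite index, as $K(K_1 \cap U) \subseteq H_1$. This contradicts the choice of $\Delta$.
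\end{proof}

\section{Cocycles}

Here we estimate the probability that a given chain of large density is a cycle. The dependencies among the equations are cocycles of a finite $p$-group, so we begin by bounding the number of those.

\begin{lem} \label{CocycleLem}
Let $Q$ be a $d$-generated finite $p$-group that acts faithfully and transitively on a set $Y$ of size $n$. Let $M$ be a submodule of $\F[Y]$ of codimension $c$, generated by $m$ elements, and let $W = C(Y)/M^\perp$ be its dual. For every positive integer $s$ with $p^s \leq n$ we have
\begin{equation}
\dim H^1(Q,W) \leq m \log_p |Q| + s(d+1)c + \frac{dn}{p^s}.
\end{equation}
\end{lem}

\begin{proof}
Put $Y_0 = Y$. Given the $Q$-set $Y_i$ with $i < s$, let $Q_i$ be the permutation group induced on it, choose a central subgroup $Z_i$ of order $p$ in $Q_i$, and set $Y_{i+1} = Y_i/Z_i$. By transitivity $Z_i$ acts freely on $Y_i$, so $|Y_i| = n/p^i$. Let $Q_s$ be the group induced on $Y_s$. We regard $C(Y_i)$ as a submodule of $C(Y)$, and put
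\begin{equation}
B_i = C(Y_i) \cap M^\perp, \qquad W_i = C(Y_i)/B_i \subseteq W, \qquad h_i = \dim H^1(Q_i, W_i).
\end{equation}

Fix $i < s$. Since $Z_i$ is cyclic, each of its cohomology groups with coefficients in $B_i$ has dimension at most $\dim B_i \leq c$. The module $C(Y_i)$ is free over $Z_i$, with invariants $C(Y_{i+1})$, so the long exact sequence gives
\begin{equation} \label{SmallEq}
\dim H^1(Z_i, W_i) \leq c, \qquad \dim W_i^{Z_i}/W_{i+1} \leq c .
\end{equation}
For a $d$-generated group, the dimension of the first cohomology is at most $d$ times that of the module. By inflation-restriction and \eqref{SmallEq},
\begin{equation} \label{FirstStepEq}
h_i \leq c + \dim H^1\big(Q_i/Z_i, W_i^{Z_i}\big) \leq (d+1)c + \dim H^1(Q_i/Z_i, W_{i+1}).
\end{equation}

The kernel $K$ of $Q_i/Z_i \to Q_{i+1}$ acts trivially on $W_{i+1}$. A second application of inflation-restriction yields
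\begin{equation}
\dim H^1(Q_i/Z_i, W_{i+1}) \leq h_{i+1} + \dim \Hom_Q\big(K/\Phi(K), W\big).
\end{equation}
For any finite $\F[Q]$-module $A$, the space $\Hom_Q(A,W)$ is dual to $M \otimes_{\F[Q]} A$, so its dimension is at most $m \dim A$. Combining this with \eqref{FirstStepEq}, we obtain
\begin{equation}
h_i \leq h_{i+1} + (d+1)c + m \log_p \frac{|Q_i|}{|Q_{i+1}|}.
\end{equation}
The lemma follows by summing over $i < s$, because $h_s \leq d \dim W_s \leq dn/p^s$.
\end{proof}

\begin{prop} \label{ProbProp}
Let $F$ be the free pro-$p$ group on $x_1, \dots, x_d$, and let $U$ be a subgroup of finite index $n$, with normal core $R$. Let $\lambda_1, \dots, \lambda_m \in \F[U \backslash F]$ generate a submodule of codimension $c$, and let $s$ be a positive integer with $p^s \leq n$. Then the set
\begin{equation} \label{EventEq}
\Big\{ (r_1, \dots, r_m) \in R^m \ \Big| \ \sum_{i=1}^m \lambda_i\, \partial r_i = 0 \Big\}
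\end{equation}
has Haar measure at most $p^{-e}$ in $F^m$, where
\begin{equation}
e = (d-1)n - (s+1)(d+1)c - \frac{dn}{p^s}.
\end{equation}
\end{prop}

\begin{proof}
Put $Q = F/R$, let $M$ be the submodule generated by the $\lambda_i$, and let $W$ be its dual. For $a,b \in R$ and $g \in F$, the equalities
\begin{equation} \label{HomEq}
\partial(ab) = \partial a + \partial b, \qquad \partial(gag^{-1}) = g\, \partial a
\end{equation}
hold in $\F[Q]^d$. By the first of them, the set \eqref{EventEq} is the kernel of a homomorphism $R^m \to M^d$. If $T$ is the image of this homomorphism, then the measure in question equals
\begin{equation} \label{MeasureEq}
|Q|^{-m}\, p^{-\dim T}.
\end{equation}

By the second equality in \eqref{HomEq}, $T$ is spanned by the vectors $\mu\, \partial a$ with $\mu \in M$ and $a \in R$. Identify $W^d$, the dual of $M^d$, with the space of cocycles $F \to W$. By \eqref{FoxEq}, the annihilator of $T$ consists of the cocycles that vanish on $R$, that is, of the cocycles of $Q$. The coboundaries form a space of dimension at most $\dim W = n-c$, so
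\begin{equation}
\dim T \geq (d-1)(n-c) - \dim H^1(Q,W).
\end{equation}
Lemma \ref{CocycleLem} now gives $\dim T \geq e - m\log_p|Q|$, and it remains to substitute this into \eqref{MeasureEq}.
\end{proof}

\section{Freeness}

We are ready to put the pieces together. From now on, $p$ is odd.

\begin{proof}[Proof of Theorem \ref{Main}]
By \eqref{RangeEq}, the number
\begin{equation}
\gamma = (d-1) - \frac{d-1}{p-1} - m
\end{equation}
is positive. Choose a positive integer $s$, and then an $\epsilon > 0$, such that
\begin{equation} \label{ChoiceEq}
\frac{d}{p^s} \leq \frac{\gamma}{4}, \qquad (s+1)(d+1)\epsilon \leq \frac{\gamma}{4}.
\end{equation}
For $j \geq s$ and $n = p^j$, let $\mathcal E_j \subseteq F^m$ be the union of the sets \eqref{EventEq}, taken over all subgroups $U$ of index $n$ in $F$, and all tuples $\lambda \in \F[U \backslash F]^m$ whose entries generate a submodule of codimension at most $\epsilon n$.

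By Schreier's formula, a subgroup of index $p^i$ in $F$ has rank $(d-1)p^i + 1$, so it has at most $p^{(d-1)p^i+1}$ subgroups of index $p$. Multiplying over $i < j$, we see that the number of subgroups of index $n$ in $F$ is at most
\begin{equation}
p^{\,j + (d-1)n/(p-1)}.
\end{equation}
For each of them there are at most $p^{mn}$ choices of $\lambda$. By Proposition \ref{ProbProp} and \eqref{ChoiceEq}, the measure of $\mathcal E_j$ is at most
\begin{equation}
p^{\,j + (d-1)n/(p-1)} \cdot p^{mn} \cdot p^{-(d-1)n + \gamma n/2} = p^{\,j - \gamma n/2}.
\end{equation}
These bounds are summable, so almost every tuple in $F^m$ belongs to only finitely many of the sets $\mathcal E_j$.

Fix such a tuple $(r_1, \dots, r_m)$, and let $G$ be the group it defines. Since $m < d$, the group $G$ is infinite. By Lemma \ref{SingLem}(1), it suffices to show that the family $\mathcal S$ of singular subgroups of infinite index in $G$ is empty.

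Suppose that it is not. By Lemma \ref{SingLem}(2) and Corollary \ref{CritCor}, there is a critical $H \in \mathcal S$. Pick a nonzero $\lambda \in \F\llb H \backslash G\rrb^m$ with $\lambda J = 0$. The submodule $M$ generated by the entries of $\lambda$ has density $1$. Hence, in the tower \eqref{TowerEq}, the codimension of $M_j$ in $\F[X_j]$ is at most $\epsilon p^j$ for all large $j$.

Write $X_j = U \backslash F$, where $U$ has index $p^j$ in $F$. The relators act trivially on $X_j$, so they lie in the core of $U$. The image of $\lambda$ in $\F[X_j]^m$ is annihilated by $J$, and its entries generate $M_j$. Thus $(r_1, \dots, r_m) \in \mathcal E_j$ for all large $j$, contrary to our choice.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MainCor}]
For the given values of $d$, inequality \eqref{RangeEq} holds with $m = 1$. The subgroup $F^p[F,[F,F]]$ is open in $F$, so it contains a relator $r \neq 1$ for which the conclusion of Theorem \ref{Main} holds. Let $G = F/\langle\langle r \rangle\rangle$. The presentation is minimal, so $H^2(G,\F)$ is one-dimensional, and $G$ has cohomological dimension $2$. By the choice of $r$, the cup product on $H^1(G,\F)$ is zero (see \cite[Proposition 3.9.13]{NSW}). Hence $G$ is neither free nor Demushkin.

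A Demushkin group, of finite or infinite rank, is not free. So a Demushkin subgroup of $G$ would have to be open. But a pro-$p$ group of finite cohomological dimension with an open Poincar\'e duality subgroup is itself a Poincar\'e duality group (see \cite[I.4.5]{Ser}), and $G$ is not one. This proves (1).

For (2), consider $G \times \Z^{n-2}$. By the K\"unneth formula it has cohomological dimension $n$, and the classes coming from $H^1(G,\F)$ pair trivially with all classes of degree $n-1$. So it is not a Poincar\'e duality group. If $H$ is a subgroup of infinite index, then either the image of $H$ in $G$ has infinite index, and is thus free, or $H \cap \Z^{n-2}$ has rank less than $n-2$. In both cases, the cohomological dimension of $H$ is at most $n-1$.
\end{proof}

\end{document}
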